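\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}
\def\d{\mathrm d}\def\e{\mathrm e}\def\i{\mathrm i}
\def\<{\langle}\def\>{\rangle}\def\vv{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}

\title{\bf Brownian Absolute Continuity and Applications for Stochastic Heat Equations with Multiplicative Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We identify the null sets of the transition probabilities of the stochastic heat equation on the circle with multiplicative space-time white noise $\sigma(u)\dot W$ and a bounded measurable functional drift. For every non-degenerate $\sigma$ of class $C_b^{1,\alpha}$, the law of the solution at any positive time is equivalent to the law of $\Phi^{-1}(B)$, where $\Phi'=1/\sigma$ and $B$ is a Brownian loop. A local version covers the real line, arbitrary boundary conditions and coefficients with zeros. The proof uses Malliavin integration by parts along an explicit anticipating direction. As applications we describe invariant measures, prove a Cameron--Martin theorem, and show that the solution is a semimartingale in the space variable. The result fails for systems.
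\end{abstract}

\section{Introduction}

The formula of Bismut \cite{B} and Elworthy--Li \cite{EL} describes how a transition probability depends on its starting point. For stochastic partial differential equations (SPDEs) with multiplicative noise it yields the strong Feller property \cite{PZ}. Bao, Wang and Yuan \cite{BWY} established it for equations with delay, and Wang and Zhang \cite{WZ} proved the related log-Harnack inequality for multiplicative space-time white noise. A main use of such estimates is the study of heat kernels and invariant measures. They show that all transition probabilities have the same null sets, but they do not say which sets these are. The resulting heat kernel is a density with respect to an unknown measure.

For additive noise one expects a Gaussian reference measure. This has been confirmed in many cases: by Girsanov's theorem, by Kolmogorov equations \cite{DD}, and by the time-shifted Girsanov method \cite{MS,MRS}. Coe, Hairer and Tolomeo \cite{CHT} treated a borderline case, the 2D Navier--Stokes equations, by exploiting the conservative structure of the nonlinearity. See also \cite{W14} for quasi-invariance under shifts.

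For multiplicative white noise, the only case we know to have been settled is $\sigma(u)=u$. There $\log u$ solves the KPZ equation, which preserves Brownian motion exactly \cite{BG,FQ,GQ}, and absolute continuity with respect to Brownian motion follows from the KPZ line ensemble \cite{CH} or from the strong Feller property \cite{HM}. A general nonlinear $\sigma$ admits no known explicit invariant measure. The available results linearize small increments of the solution, and deduce particular path properties from this (see \cite{FKM,HP,QTWX}). In this paper we determine the whole measure class.

Let $\T=\R/\mathbb Z$, let $H=L^2(\T)$ with norm $\|\cdot\|$, and let $W$ be a cylindrical Wiener process on $H$, with respect to a filtration satisfying the usual conditions. Fix $\tau\ge0$, put $\mathscr C=C([-\tau,0];H)$, and write $X_t(\theta)=X(t+\theta)$ for $\theta\in[-\tau,0]$. We study
\begin{equation}\label{E}
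\d X(t)=\big\{\tfrac12\Delta X(t)+F(X_t)\big\}\d t+\sigma(X(t))\d W(t),\qquad X_0=\xi\in\mathscr C,
\end{equation}
where $\sigma(X(t))$ acts by pointwise multiplication, under the following conditions.
\begin{enumerate}
\item[(A1)] $F:\mathscr C\to H$ is bounded and measurable.
\item[(A2)] $\sigma\in C^1(\R)$, $0<\inf\sigma\le\sup\sigma<\infty$, and $\sigma'$ is bounded and $\alpha$-H\"older continuous for some $\alpha\in(0,1]$.
\end{enumerate}
By Girsanov's theorem, \eqref{E} has a mild solution on some probability space, which is unique in law. For $t>0$ it belongs to $C(\T)$. Let
$$\Phi(z)=\int_0^z\frac{\d r}{\sigma(r)},\qquad \Psi=\Phi^{-1},$$
acting on functions by composition. Let $B$ be the sum of a standard Brownian bridge on $[0,1]$ and an independent $N(0,1)$ constant. Denote by $\mu_B$ the law of $B$ and by $\nu$ the law of $\Psi(B)$. We regard laws on $C(\T)$ also as laws on $H$.

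\begin{thm}[Equivalence]\label{T1}
Assume {\rm (A1)} and {\rm (A2)}. For all $\xi\in\mathscr C$ and $t>0$, the law of $X(t)$ is equivalent to $\nu$. That is, $X(t)$ has a strictly positive density with respect to $\nu$.
\end{thm}

The second result needs no boundary condition, growth condition or uniqueness of solutions. By Wiener measure on a compact interval we mean the law of standard Brownian motion with Lebesgue-distributed initial value.

\begin{thm}[Local Absolute Continuity]\label{T2}
Let $\sigma\in C(\R)$ be positive and of class $C^{1,\alpha}_{\rm loc}$ on an open interval $I$, and let $\Phi$ be a primitive of $1/\sigma$ on $I$. Let $\mathscr D\subset\R$ be an open interval, $t>0$, and $\dot W$ a space-time white noise on $[0,t]\times\R$. Suppose that a continuous adapted field $u$ on $[0,t]\times\mathscr D$ satisfies
$$\partial_su=\tfrac12\partial_x^2u+b+\sigma(u)\dot W$$
against test functions in $C_c^\infty(\mathscr D)$, where $b$ is progressively measurable and a.s.\ square integrable on compact subsets of $[0,t]\times\mathscr D$. Then for every compact interval $J\subset\mathscr D$ and every Wiener null set $\mathscr N\subset C(J)$,
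$$\P\big(u(t,J)\subset I,\ \Phi(u(t,\cdot))|_J\in\mathscr N\big)=0.$$
\end{thm}

For $\sigma(u)=u$ this recovers the local Brownian property of the KPZ equation without exact solvability. For $\sigma(u)=\sqrt{u^+}$ it applies to the density of super-Brownian motion \cite{KS}: where it is positive, $2\sqrt{u(t,\cdot)}$ is locally absolutely continuous with respect to Brownian motion.

The problem is critical. In general $\Phi(u)$ differs from the additive-noise solution by a term which misses the Cameron--Martin space by a logarithm. The theorems hold because of a cancellation, and Theorem \ref{T3} shows that the conclusion fails for a smooth system of two equations.

Section 2 contains the proofs. Section 3 gives the applications and the counterexample. The Appendix records the known estimates that we use for the equation without drift.

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

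Until the proof of Theorem \ref{T2} we assume (A2). By Girsanov's theorem, $F$ does not affect the null sets of the law of $(X(s))_{s\in[0,t]}$. So we consider
\begin{equation}\label{E0}
\d u=\tfrac12\Delta u\,\d t+\sigma(u)\d W,
\end{equation}
with transition kernel $P_t$ on $H$. Let $K_t(\varphi,\cdot)$ be the law of $\Phi(u(t))$ when $u(0)=\Psi(\varphi)$. With $S_t=\e^{t\Delta/2}$, let $R_t(\varphi,\cdot)$ be the law of
$$G(t)=S_t\varphi+g(t),\qquad g(t)=\int_0^tS_{t-s}\d W(s).$$
In products of kernels, time runs from left to right. We write $f=\sum_kf_ke_k$ with $e_k(x)=\e^{\i kx}$; all Fourier indices run over $2\pi\mathbb Z$. For $k\ne0$, the modes $g_k(t)$ and $B_k$ have variances $(1-\e^{-k^2t})/k^2$ and $1/k^2$. Given the other modes, both zero modes are non-degenerate Gaussian. Hence Kakutani's theorem gives
\begin{equation}\label{Kak}
R_t(\varphi,\cdot)\sim\mu_B,\qquad t>0,\ \varphi\in H.
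\end{equation}

The idea of the proof is as follows. Formally, $v=\Phi(u)$ solves
$$\partial_tv=\tfrac12\Delta v+\tfrac12\sigma'(\Psi(v))\{(\partial_xv)^2-\infty\}+\dot W .$$
We switch off the nonlinear term during the last $h$ units of time, in the spirit of \cite{FP}. By \eqref{Kak} this produces a law equivalent to $\mu_B$, and we show that it converges in total variation as $h\to0$. Replacing $2h$ by $h$ displaces the solution by about $h^{1/2}$ in $H$, while $\nabla R_hf$ has size $h^{-1/2}$. So a gradient estimate alone gives a bound of order one at each dyadic scale. As in \cite{BWY}, we write the displacement as a Malliavin derivative along a direction $V$ and integrate by parts. Here $V$ is anticipating, and is chosen so that its divergence is small. The reason is the identity $(\partial_xg)^2\partial_x^2g=\frac13\partial_x(\partial_xg)^3$, which also underlies the invariance of Brownian motion for the KPZ equation.

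Let $[\cdot]_\beta$ be the $\beta$-H\"older seminorm. Fix
$$\kappa=\frac\alpha{20},\qquad\beta=\frac12-\frac\kappa4,\qquad\eta=\frac\kappa8,\qquad T=h^{1-\kappa},$$
where $h>0$ is so small that $4h\le T\le1$. Then $\alpha\beta\ge9\kappa$, and
\begin{equation}\label{par}
T^{\beta(1+\alpha/2)}\le h^{\frac12+\eta},\qquad h^{\frac14}T^{\frac{\beta-1}2}\le h^\eta,\qquad T^{\frac\beta2+\frac38}\le h^{\frac12+\kappa+\eta}.
\end{equation}

\begin{prp}\label{P}
There is a constant $C$, depending only on $\sigma$ and $\alpha$, such that for all $\varphi\in C^\beta(\T)$ and $a\in[0,T-2h]$,
$$\big\|(R_aK_{T-h-a}R_h)(\varphi,\cdot)-(R_aK_{T-2h-a}R_{2h})(\varphi,\cdot)\big\|_{\rm var}\le C(1+[\varphi]_\beta)^3h^\eta.$$
\end{prp}

We need three lemmas. In them, constants implied by $\lesssim$ do not depend on $h$, $\varphi$, or the times and points involved. We write $\|\cdot\|_p$ for the $L^p(\P)$ norm of a scalar or Hilbert-valued random variable. Put
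$$M=1+[\varphi]_\beta,\qquad\gamma(x)=\sigma'(\Psi(\varphi(x))),$$
so that $\gamma$ is bounded and $[\gamma]_{\alpha\beta}\lesssim M$. Let $|x|$ be the distance to $0$ in $\T$. For $t\le4$ the kernel of $S_t$ satisfies $p_t(x)\asymp t^{-1/2}\e^{-|x|^2/2t}$. Hence, for fixed $m\ge0$,
\begin{equation}\label{hk}
(\sqrt T+|x|)^mp_t(x)\lesssim T^{m/2}p_{2t}(x),\qquad p_t^2\asymp t^{-1/2}p_{t/2},\qquad 0<t\le T.
\end{equation}
For $0\le a\le c$ define
\begin{equation}\label{Q}
Q_{a,c}=\tfrac12S_{c-a}\big(G(a)^2\big)+\int_a^cS_{c-s}\big(G(s)\d W(s)\big)-\tfrac12G(c)^2 .
\end{equation}
This expression does not change if a constant is subtracted from $G$.

\begin{lem}\label{L1}
Let $0\le a\le c\le T$, and let $u$ solve \eqref{E0} on $[a,T]$ with $u(a)=\Psi(G(a))$. Then for all $x\in\T$ we have $\|Q_{a,c}(x)\|_2\lesssim M^2T^\beta$ and
$$\|\Phi(u(c,x))-G(c,x)-\gamma(x)Q_{a,c}(x)\|_2\lesssim M^3T^{\beta(1+\alpha/2)}.$$
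\end{lem}

\begin{proof}
Fix $x$ and put $\rho(y)=M(\sqrt T+|y-x|)^\beta$. Write $Z=O_m$ if the adapted field $Z$ on $[a,T]\times\T$ satisfies $\|Z(s,y)\|_p\le C_p\rho(y)^m$ for every $p\ge2$. Let $\mathscr IZ(s)=\int_a^sS_{s-r}(Z(r)\d W(r))$. By \eqref{hk}, the Minkowski and Burkholder inequalities, and $T^{1/4}\le\rho$,
$$Z=O_m\quad\Longrightarrow\quad S_{s-a}Z(a)=O_m,\quad\mathscr IZ=O_{m+1}.$$
Put $\bar G=G-\varphi(x)$. Then $\bar G=O_1$ and $\bar G(s)=S_{s-a}\bar G(a)+\mathscr I1(s)$. Using $\bar G$ in \eqref{Q} gives the first assertion.

Let $u_0=\Psi(\varphi(x))$, $\sigma_0=\sigma(u_0)$ and $\gamma_0=\gamma(x)$. By (A2),
\begin{align*}
\Psi(\varphi(x)+r)&=u_0+\sigma_0r+\tfrac12\sigma_0\gamma_0r^2+O(|r|^{2+\alpha}),\\
\Phi(u_0+r)&=\varphi(x)+\sigma_0^{-1}r-\tfrac12\gamma_0\sigma_0^{-2}r^2+O(|r|^{2+\alpha}).
\end{align*}
We use the equation $u(s)=S_{s-a}\Psi(G(a))+\mathscr I\sigma(u)(s)$ three times. First, $u-u_0=O_1$. Next, $u-u_0-\sigma_0\bar G=O_2$. This field is also $O_1$, hence it is $O_{1+\alpha}$. Consequently
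$$\sigma(u)=\sigma_0+\sigma_0\gamma_0\bar G+O_{1+\alpha},\qquad(u-u_0)^2=\sigma_0^2\bar G^2+O_{2+\alpha}.$$
The third use gives
$$u-u_0=\sigma_0\bar G+\sigma_0\gamma_0\big\{\tfrac12S_{s-a}(\bar G(a)^2)+\mathscr I\bar G\big\}+O_{2+\alpha}.$$
Inserting these in the expansion of $\Phi$, we get $\Phi(u(s))=G(s)+\gamma_0Q_{a,s}+O_{2+\alpha}$. Now evaluate at $(c,x)$.
\end{proof}

Let $D$ and $\delta$ be the Malliavin derivative and divergence over $\mathfrak H=L^2([0,T]\times\T)$; see \cite{N}. The $H$-valued variable $Q_{a,c}$ is square integrable and lies in the chaoses of order at most two. So $DQ_{a,c}$ is defined, as a random operator from $\mathfrak H$ to $H$. Spatial locality makes its operator norm small.

\begin{lem}\label{L2}
For $0\le a\le c\le T$, $\ \big\|\,\|DQ_{a,c}\|_{\rm op}\big\|_4\lesssim MT^{\frac\beta2+\frac38}$.
\end{lem}

\begin{proof}
Write $Q=Q_{a,c}$ and $\bar G=G-\varphi(x)$. The derivative $D_{s,y}Q(x)$ vanishes for $s>c$. For $s<c$ it equals
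\begin{align*}
&1_{\{s<a\}}\int p_{c-a}(x-z)\bar G(a,z)p_{a-s}(z-y)\d z+\big\{1_{\{s>a\}}\bar G(s,y)-\bar G(c,x)\big\}p_{c-s}(x-y)\\
&\qquad+\int_{s\vee a}^c\!\int p_{c-r}(x-z)p_{r-s}(z-y)W(\d r,\d z).
\end{align*}
By \eqref{hk}, the last term is Gaussian with variance at most
$$Cp_{(c-s)/2}(x-y)\int_s^c\frac{\d r}{\sqrt{(c-r)(r-s)}}\lesssim\sqrt T\,p_{c-s}(x-y)^2.$$
For the other terms we use \eqref{hk} and $\|\bar G(r,z)\|_4\lesssim M(\sqrt T+|z-x|)^\beta$. Altogether,
$$\|D_{s,y}Q(x)\|_4\lesssim MT^{\beta/2}p_{2(c-s)}(x-y).$$
Hence $\|\<DQ(x),DQ(x')\>_{\mathfrak H}\|_2\lesssim M^2T^\beta\int_0^Tp_{4s}(x-x')\d s$. Since $\|DQ\|_{\rm op}^2\le\|DQ(DQ)^*\|_{HS}$,
$$\E\|DQ\|_{\rm op}^4\le\iint\E\<DQ(x),DQ(x')\>_{\mathfrak H}^2\,\d x\d x'\lesssim M^4T^{2\beta}\Big(\int_0^T\|p_{4s}\|\d s\Big)^2 .$$
As $\|p_{4s}\|\lesssim s^{-1/4}$, the right side is at most $CM^4T^{2\beta+3/2}$.
\end{proof}

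The next lemma is the heart of the proof. Put
$$t_1=T-2h,\qquad t_2=T-h,\qquad t_3=T-h/2.$$
Recall that $D_VG(t)=\int_0^tS_{t-r}V(r)\d r$ for any random $V\in\mathfrak H$.

\begin{lem}\label{L3}
There is an $\mathfrak H$-valued random variable $V$ in the second chaos such that
$$\big\|S_{h/2}(\gamma Q_{t_1,t_2})-D_VG(t_3)\big\|_2\lesssim M^2h^{\frac12+\eta},\qquad\|V\|_2\lesssim h^{-\kappa},\qquad\|\delta(V)\|_2\lesssim Mh^\eta .$$
\end{lem}

\begin{proof}
(a) \emph{Chaos expansion of $Q$.} Let $m(s)=\partial_xS_s\varphi$ and $w_k(s)=\i kg_k(s)$. Then
\begin{equation}\label{cov}
\E\big[w_k(s)\overline{w_l(s')}\big]=1_{\{k=l\}}\e^{-k^2|s-s'|/2}\big(1-\e^{-k^2(s\wedge s')}\big).
\end{equation}
Let $G^L,W^L$ be the projections of $G,W$ on the modes $|k|\le L$. By It\^o's formula,
$$\d(G^L)^2=\Big\{\tfrac12\Delta\big((G^L)^2\big)-(\partial_xG^L)^2+\sum_{|k|\le L}1\Big\}\d s+2G^L\d W^L .$$
Write this in mild form and let $L\to\infty$ in each Fourier coefficient. With colons denoting Wick products, we obtain $Q_{a,c}=Q^{(0)}+Q^{(1)}+Q^{(2)}$, where
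\begin{equation}\label{chaos}
\begin{split}
Q^{(0)}&=\frac12\int_a^cS_{c-s}\big\{m(s)^2-p_{2s}(0)\big\}\d s,\\
Q^{(1)}&=\sum_{k,l}e_{k+l}\int_a^c\e^{-(k+l)^2(c-s)/2}m_k(s)w_l(s)\d s,\\
Q^{(2)}&=\frac12\sum_{k,l}e_{k+l}\int_a^c\e^{-(k+l)^2(c-s)/2}\,\wick{w_kw_l}(s)\,\d s .
\end{split}
\end{equation}
From now on $(a,c)=(t_1,t_2)$. Let $\vartheta(k)=1\wedge(hk^2)^{-1}$, so that
$$\sum_k\vartheta(k)\lesssim h^{-1/2},\qquad\int_{t_1}^{t_2}\!\!\int_{t_1}^{t_2}\e^{-k^2|s-s'|/2}\d s\d s'\lesssim h^2\vartheta(k).$$
For $s\ge t_1\ge T/2$ we have $\sup_x|m(s,x)|\lesssim MT^{(\beta-1)/2}$ and $p_{2s}(0)\lesssim T^{-1/2}$. Thus
$$\|Q^{(0)}\|\lesssim M^2hT^{\beta-1},\qquad\|Q^{(1)}\|_2^2\lesssim h^2\sum_{k,l}|m_k(t_1)|^2\vartheta(l)\lesssim M^2h^{3/2}T^{\beta-1}.$$
By \eqref{par}, $\|Q^{(0)}+Q^{(1)}\|_2\lesssim M^2h^{1/2+\eta}$. Only $Q^{(2)}$ remains to be treated.

(b) \emph{The direction.} Let $N=h^{-1/2-\kappa}$. Below, $n$ always stands for $j+k+l$, and $\chi$ is the indicator of $\{|k|,|l|,|n|\le N\}$. Define
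$$\psi_n^s(r)=1_{\{r<s\}}n^2\e^{-n^2(s-r)/2}e_n,\qquad V=\frac12\sum_{j,k,l}\chi\,\gamma_j\int_{t_1}^{t_2}\wick{w_kw_l}(s)\,\psi_n^s\,\d s .$$
The sum is finite and $V$ is real. Direct integration gives
\begin{equation}\label{psi}
\begin{gathered}
\int_0^{t_3}S_{t_3-r}\psi_n^s(r)\d r=\e^{-n^2(t_3-s)/2}(1-\e^{-n^2s})e_n,\qquad\delta(\psi_n^s)=\i n\,w_{-n}(s),\\
0\le\<\psi_n^s,\psi_{n'}^{s'}\>_{\mathfrak H}\le1_{\{n=n'\}}n^2\e^{-n^2|s-s'|/2},
\end{gathered}
\end{equation}
where $\delta$ is extended complex-linearly and the inner product is Hermitian. The variables $\wick{w_kw_l}$ are orthogonal for different unordered pairs $\{k,l\}$. Therefore
$$\|V\|_2^2\lesssim h\sum_{j,k,l}\chi|\gamma_j|^2\lesssim hN^2=h^{-2\kappa}.$$

(c) \emph{The derivative along $V$.} For $0<r\le1$, Parseval's identity gives
\begin{equation}\label{gam}
\sum_j|\gamma_j|^2(1\wedge j^2r)\lesssim\int p_r(y)\|\gamma(\cdot+y)-\gamma\|^2\d y\lesssim M^2r^{\alpha\beta}.
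\end{equation}
By \eqref{chaos} and \eqref{psi},
$$S_{h/2}(\gamma Q^{(2)})-D_VG(t_3)=\frac12\sum_{j,k,l}\gamma_je_n\int_{t_1}^{t_2}A_{jkl}(s)\,\wick{w_kw_l}(s)\,\d s,$$
where
\begin{align*}
A_{jkl}(s)&=\e^{-n^2h/4}\big\{\e^{-(k+l)^2(t_2-s)/2}-\chi\,\e^{-n^2(t_2-s)/2}(1-\e^{-n^2s})\big\},\\
|A_{jkl}(s)|&\le\e^{-n^2h/4}\big\{(1\wedge|j|\sqrt h)+\e^{-n^2T/2}+(1-\chi)\big\}.
\end{align*}
Terms with different $n$ are orthogonal in $H$, and for fixed $n$ the pair $\{k,l\}$ determines $j$. So the squared norm of this difference is at most
$$Ch^2\sum_{j,k,l}|\gamma_j|^2\e^{-n^2h/2}\,\vartheta(|k|\vee|l|)\big\{(1\wedge j^2h)+\e^{-n^2T}+(1-\chi)\big\}.$$
For fixed $j$, sum over $(n,k)$ or over $(n,l)$. Using \eqref{gam}, $\e^{-n^2h/2}\lesssim\vartheta(n)$ and $\sum_{|k|>N}\vartheta(k)\lesssim(hN)^{-1}$, we obtain the bound
$$Ch\big\{M^2h^{\alpha\beta}+(h/T)^{1/2}+(\sqrt hN)^{-1}\big\}\lesssim M^2h^{1+\kappa/2}.$$
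Together with (a), this proves the first assertion.

(d) \emph{The divergence.} By \eqref{psi} and the action of $\delta$ on the chaoses,
$$\delta(V)=\frac\i2\sum_{j,k,l}\chi\,\gamma_j\,n\int_{t_1}^{t_2}\wick{w_kw_lw_{-n}}(s)\,\d s.$$
Put $(k_1,k_2,k_3)=(k,l,-n)$, so that $j=-(k_1+k_2+k_3)$. Every factor except $n=-k_3$ is symmetric in $(k_1,k_2,k_3)$. Hence $n$ may be replaced by its symmetrization $j/3$:
\begin{equation}\label{cancel}
\delta(V)=\frac\i6\sum_{|k_1|,|k_2|,|k_3|\le N}j\gamma_j\int_{t_1}^{t_2}\wick{w_{k_1}w_{k_2}w_{k_3}}(s)\,\d s .
\end{equation}
By orthogonality and \eqref{gam} with $r=N^{-2}$,
$$\|\delta(V)\|_2^2\lesssim h^2N^2\sum_{|j|\le3N}j^2|\gamma_j|^2\lesssim M^2h^2N^{4-2\alpha\beta}\le M^2h^{\alpha\beta-4\kappa}\le M^2h^{5\kappa}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{P}]
Let $u$ be as in Lemma \ref{L1}. For $i=1,2$ put
$$v_i=G(t_3)+S_{t_3-t_i}\big\{\Phi(u(t_i))-G(t_i)\big\},\qquad r_i=S_{t_3-t_i}(\gamma Q_{a,t_i}).$$
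The law of $v_i$ is $(R_aK_{t_i-a}R_{t_3-t_i})(\varphi,\cdot)$. Let $f$ be measurable with $|f|\le1$, and put $\tilde f=R_{h/2}f$. We must bound $\E\tilde f(v_2)-\E\tilde f(v_1)$. By the Bismut formula for additive noise, $\tilde f$ is continuously differentiable and $\|\nabla\tilde f\|\le(2/h)^{1/2}$.

Put $U_\theta=G(t_3)+(1-\theta)r_1+\theta r_2$. By Lemma \ref{L1} and \eqref{par},
\begin{equation}\label{int}
\Big|\E\tilde f(v_2)-\E\tilde f(v_1)-\int_0^1\E\<\nabla\tilde f(U_\theta),r_2-r_1\>\d\theta\Big|\lesssim M^3h^\eta .
\end{equation}
By \eqref{Q} we have $Q_{a,t_2}=S_hQ_{a,t_1}+Q_{t_1,t_2}$. Hence
$$r_2-r_1=S_{h/2}(\gamma Q_{t_1,t_2})+S_{h/2}\big\{\gamma S_hQ_{a,t_1}-S_h(\gamma Q_{a,t_1})\big\}.$$
By Lemma \ref{L1} and $[\gamma]_{\alpha\beta}\lesssim M$, the last term has norm at most $CM^3h^{\alpha\beta/2}T^\beta$. So \eqref{par} and Lemma \ref{L3} give
\begin{equation}\label{rr}
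\|r_2-r_1-D_VG(t_3)\|_2\lesssim M^3h^{1/2+\eta}.
\end{equation}
Finally, the chain rule and the duality between $D$ and $\delta$ yield
$$\E\<\nabla\tilde f(U_\theta),D_VG(t_3)\>=\E\big[\tilde f(U_\theta)\delta(V)\big]-\E\big\<\nabla\tilde f(U_\theta),(1-\theta)D_Vr_1+\theta D_Vr_2\big\>.$$
Here $\|D_Vr_i\|\lesssim\|DQ_{a,t_i}\|_{\rm op}\|V\|_{\mathfrak H}$. By Lemmas \ref{L2} and \ref{L3} and \eqref{par}, the absolute value of the right side is at most
$$CMh^\eta+Ch^{-1/2}MT^{\frac\beta2+\frac38}h^{-\kappa}\lesssim Mh^\eta.$$
Combining this with \eqref{int} and \eqref{rr} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $\varphi\in H$ and $t>0$. We show that $\mu:=K_t(\varphi,\cdot)$ is equivalent to $\mu_B$.

(1) Let $\mu_h=(K_{t-h}R_h)(\varphi,\cdot)$. By \eqref{Kak}, $\mu_h\ll\mu_B$. Since $\mu_h$ is the law of $S_h\Phi(u(t-h))+\int_{t-h}^tS_{t-s}\d W(s)$, it converges weakly on $H$ to $\mu$ as $h\to0$.

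Suppose that $T\le t/2$. Apply Proposition \ref{P} with $a=0$, and integrate its initial point against $K_{t-T}(\varphi,\cdot)$. By Theorem \ref{TA}(1), the third moment of $[\cdot]_\beta$ under this measure is bounded uniformly in $h$. Thus $\|\mu_h-\mu_{2h}\|_{\rm var}\le Ch^\eta$. So $(\mu_{2^{-n}h})_{n\ge0}$ is Cauchy in total variation, its limit is $\mu$, and
$$\|\mu-\mu_h\|_{\rm var}\le Ch^\eta .$$
In particular, $\mu\ll\mu_B$.

(2) For small $\vv>0$ and $0\le h\le\vv$, let $\pi_h=(R_{1-\vv}K_{\vv-h}R_h)(0,\cdot)$. Suppose that $0<2h\le\vv$. If $T\ge\vv$, apply Proposition \ref{P} with $a=T-\vv$ and initial law $R_{1-T}(0,\cdot)$. If $T<\vv$, apply it with $a=0$ and initial law $(R_{1-\vv}K_{\vv-T})(0,\cdot)$. In both cases Theorem \ref{TA}(1) gives $\|\pi_h-\pi_{2h}\|_{\rm var}\le Ch^\eta$, with $C$ independent of $\vv$. Summing as in (1), we obtain
$$\|R_1(0,\cdot)-(R_{1-\vv}K_\vv)(0,\cdot)\|_{\rm var}=\|\pi_\vv-\pi_0\|_{\rm var}\le C\vv^\eta .$$
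Let $\mu(\mathscr N)=0$. By Theorem \ref{TA}(2), $K_\vv(\varphi',\mathscr N)=0$ for every $\varphi'$. Hence $R_1(0,\mathscr N)\le C\vv^\eta$ for all small $\vv$, and \eqref{Kak} gives $\mu_B(\mathscr N)=0$.
\end{proof}

For Theorem \ref{T2} we show that changing the equation away from an arc does not destroy absolute continuity on that arc. For a closed arc $J\subset\T$, let $J_r$ be its $r$-neighbourhood, and let $\nu_J$ be the law of $\Psi(B)|_J$.

\begin{lem}\label{L4}
Let $d>0$, and let $f_1,f_2,f_3$ be bounded progressively measurable fields vanishing on $J_{2d}$. If $Y$ is a mild solution on $[0,t]$ of
$$\d Y=\big\{\tfrac12\Delta Y+\partial_xf_1+f_2\big\}\d s+\{\sigma(Y)+f_3\}\d W,$$
then the law of $Y(t)|_J$ is absolutely continuous with respect to $\nu_J$.
\end{lem}

\begin{proof}
(a) Let $\vv\le1$ and $r\ge0$. Let $\omega(x)=\exp(-{\rm dist}(x,J_r)/\sqrt\vv)$, or let $\omega=1$. For $q\le\vv$ we have
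$$p_q*\omega\lesssim\omega,\qquad(p_q^2+|\partial_xp_q|)*\omega\lesssim q^{-1/2}\omega.$$
Let $u$ solve \eqref{E0} on $[s,s+\vv]$ with the same noise. The mild formulation and Gronwall's lemma with kernel $q^{-1/2}$ give
\begin{equation}\label{wt}
\E\int\omega\,|Y-u|^2(s+\vv)\le C\,\E\int\omega\,|Y-u|^2(s)+C\sum_{i=1}^3\sup_q\E\int\omega f_i(q)^2,
\end{equation}
where $C$ depends only on $\sigma$. With $f_i=0$ this applies to two solutions of \eqref{E0}.

(b) Let $f$ be a Lipschitz function on $L^2(J)$ with $|f|\le1$, viewed as a function on $H$. Let $L(\vv,r)$ be the supremum of $|P_\vv f(\varphi)-P_\vv f(\varphi')|/\|\varphi-\varphi'\|$ over distinct $\varphi,\varphi'$ which agree on $J_r$. By \eqref{wt},
\begin{equation}\label{term}
L(\vv,r)\le C\,{\rm Lip}(f)\,\e^{-r/(2\sqrt\vv)}.
\end{equation}
Let $u,u'$ be the solutions from such a pair. By \eqref{wt},
$$\E\|u(\vv)-u'(\vv)\|_{L^2(J_{4r/5})}\le C\e^{-r/(10\sqrt\vv)}\|\varphi-\varphi'\|,\qquad \E\|u(\vv)-u'(\vv)\|\le C\|\varphi-\varphi'\|.$$
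Compare the values of $P_\vv f$ at $u(\vv)$ and at $u'(\vv)$ with its value at the function equal to $u(\vv)$ on $J_{4r/5}$ and to $u'(\vv)$ elsewhere. With the gradient estimate \eqref{grad}, this gives
$$L(2\vv,r)\le CL(\vv,4r/5)+C\vv^{-1/2}\e^{-r/(10\sqrt\vv)} .$$
We iterate this inequality. Each step multiplies $r/\sqrt\vv$ by $4\sqrt2/5>1$, so the remainder tends to zero by \eqref{term}. Summing the other terms yields $L(\vv,d)\le C_d\vv$, with $C_d$ independent of $f$. Using \eqref{grad} once more,
\begin{equation}\label{loc}
|P_\vv f(\varphi)-P_\vv f(\varphi')|\le C\vv^{-1/2}\|\varphi-\varphi'\|_{L^2(J_d)}+C_d\vv\|\varphi-\varphi'\|,\qquad\varphi,\varphi'\in H.
\end{equation}

(c) Define probability measures on $L^2(J)$ by $\lambda_\vv(f)=\E P_\vv f(Y(t-\vv))$. By Theorem \ref{T1}, $\lambda_\vv\ll\nu_J$. By \eqref{wt}, $\lambda_\vv$ converges weakly to the law of $Y(t)|_J$ as $\vv\to0$.

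Let $u$ solve \eqref{E0} with $u(t-2\vv)=Y(t-2\vv)$. At time $t-\vv$, \eqref{wt} gives $\E\|Y-u\|_{L^2(J_d)}^2\le C\e^{-d/\sqrt\vv}$ and $\E\|Y-u\|^2\le C$. By \eqref{loc}, $|\lambda_\vv(f)-\lambda_{2\vv}(f)|\le C\vv$ uniformly over the functions $f$ in (b). These functions determine the total variation norm. Hence $\lambda_{2^{-n}}$ converges in total variation, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By continuity, $\{u(t,J)\subset I\}$ is a.s.\ covered by countably many events
$$\Omega_0=\Big\{u([t_0,t]\times\mathscr D_0)\subset I_0,\ \int_{t_0}^t\!\int_{\mathscr D_0}b^2\le n\Big\},$$
where $t_0<t$, the intervals $I_0\subset I$ and $\mathscr D_0\subset\mathscr D$ are compact, and $J$ lies in the interior of $\mathscr D_0$. Fix one such event. The field $u(\lambda^2s,\lambda x)$ solves an equation with coefficient $\sqrt\lambda\,\sigma$. So, by translation and Brownian scaling, we may assume $\mathscr D_0\subset(0,1)$ and regard it as an arc of $\T$.

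Choose $\tilde\sigma$ satisfying (A2) with $\tilde\sigma=\sigma$ on $I_0$, and let
$$\rho=t\wedge\inf\Big\{s\ge t_0:\ u(s,\mathscr D_0)\not\subset I_0\ \text{ or }\ \int_{t_0}^s\!\int_{\mathscr D_0}b^2>n\Big\}.$$
After an equivalent change of measure by Girsanov's theorem, we may assume $b=0$ on $(t_0,\rho]\times\mathscr D_0$.

Take a smooth $\zeta$, supported in the interior of $\mathscr D_0$, with $\zeta=1$ near $J_{2d}$ for some $d>0$. Put $Y=\zeta u$ on $[t_0,\rho]$, and continue $Y$ after $\rho$ as the solution of \eqref{E0} with coefficient $\tilde\sigma$. Then Lemma \ref{L4} applies on $[t_0,t]$, with coefficient $\tilde\sigma$ and
$$(f_1,f_2,f_3)=1_{(t_0,\rho]}\big(-\zeta'u,\ \tfrac12\zeta''u,\ \zeta\sigma(u)-\tilde\sigma(\zeta u)\big).$$
On $\Omega_0$ we have $\rho=t$ and $Y(t)=u(t)$ on $J$. The primitives of $1/\sigma$ and $1/\tilde\sigma$ differ by a constant on $I_0$. Finally, the law of $B|_J$ is equivalent to Wiener measure, since $J\subset(0,1)$. Hence $\P(\Omega_0,\ \Phi(u(t,\cdot))|_J\in\mathscr N)=0$.
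\end{proof}

\section{Invariant Measures, Quasi-Invariance and Path Properties}

For $\zeta\in C(\T)$, let $\Theta_\zeta\varphi=\Psi(\Phi(\varphi)+\zeta)$. This is the time-one map of the vector field $\varphi\mapsto\sigma(\varphi)\zeta$, and it takes the place of translation when the noise is multiplicative.

\begin{cor}
Assume {\rm (A1)} and {\rm (A2)}, and let $\xi\in\mathscr C$.
\begin{enumerate}
\item[$(1)$] For $0<s_1<\dots<s_n$, the law of $(X(s_1),\dots,X(s_n))$ is equivalent to $\nu^{\otimes n}$.
\item[$(2)$] For every invariant probability measure of the segment process, the marginal at $\theta=0$ is equivalent to $\nu$.
\item[$(3)$] For $t>0$, the laws of $X(t)$ and $\Theta_\zeta X(t)$ are equivalent if $\zeta\in H^1(\T)$, and mutually singular otherwise.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), remove $F$ by Girsanov's theorem, then use Theorem \ref{T1} and the Markov property. The marginal in (2) is a mixture of laws of $X(1)$, each equivalent to $\nu$. For (3), apply the Cameron--Martin theorem to $\mu_B$, whose Cameron--Martin space is $H^1(\T)$.
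\end{proof}

\begin{cor}
In Theorem \ref{T2}, suppose that $u(t,J)\subset I$ a.s. Then $U(x)=u(t,x)$, $x\in J$, is a semimartingale in its own filtration. More precisely,
$$\d U(x)=\ell(x)\d x+\sigma(U(x))\d\tilde B(x)$$
for a Brownian motion $\tilde B$ and an adapted process $\ell$ with $\int_J\ell^2<\infty$ a.s. Moreover, almost surely $U$ has a continuous occupation density, has no point of increase in the interior of $J$, and attains its maximum at exactly one point.
\end{cor}

\begin{proof}
The law of $\Phi(U)$ is absolutely continuous with respect to Wiener measure. By Girsanov's theorem, $\d\Phi(U)=\theta\,\d x+\d\tilde B$ with $\int_J\theta^2<\infty$ a.s. It\^o's formula gives the equation, with $\ell=\sigma(U)\{\theta+\frac12\sigma'(U)\}$. The remaining properties hold a.s.\ for Brownian paths and are preserved by increasing $C^1$ diffeomorphisms.
\end{proof}

We finish by showing that the cancellation \eqref{cancel} is essential. Let $W^1,W^2$ be independent copies of $W$, and consider on $\T$ the system
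\begin{equation}\label{sys}
\d u^1=\tfrac12\Delta u^1\d t+\d W^1,\qquad\d u^2=\tfrac12\Delta u^2\d t+u^1\d W^1+\d W^2,\qquad u(0)=0.
\end{equation}
Its noise matrix $\sigma$ is smooth, Lipschitz and invertible. The diffeomorphism $\Phi(z_1,z_2)=(z_1,z_2-\frac12z_1^2)$ satisfies $\nabla\Phi=\sigma^{-1}$, just as in the scalar case.

\begin{thm}[Systems]\label{T3}
For the solution of \eqref{sys} and any $t>0$, the law of $\Phi(u(t))$ is not absolutely continuous with respect to $\mu_B\otimes\mu_B$.
\end{thm}

\begin{proof}
Let $g^i=\int_0^tS_{t-s}\d W^i(s)$, and let $Q=Q_{0,t}$ be given by \eqref{Q} with $\varphi=0$ and $W=W^1$. Then $\Phi(u(t))=(g^1,g^2+Q)$. For $n>0$, \eqref{cov} and \eqref{chaos} give
$$\|Q_n\|_2^2\lesssim\sum_{k+l=n}\frac1{n^2(n^2+k^2+l^2)}\lesssim n^{-3}.$$
Define
$$A_n(y)=n^{-2}\!\!\sum_{\substack{k+l=n\\ n/3\le k\le2n/3}}\!\!(\i ky_k)(\i ly_l),\qquad\Lambda_N(y,z)=\frac1{\log N}\sum_{0<n\le N}n^2\,\overline{A_n(y)}\,z_n .$$
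Since $\|A_n(g^1)\|_2^2\lesssim n^{-3}$, independence gives $\|\Lambda_N(g^1,g^2)\|_2^2\lesssim1/\log N$.

The covariances \eqref{cov} are non-negative. For large $n$ they are bounded below when $n/3\le k=l\le2n/3$ and $s,s'\in[t-n^{-2},t]$. Hence $\E[\overline{A_n(g^1)}Q_n]\gtrsim n^{-3}$ for large $n$, so that $\liminf_N\E\Lambda_N(g^1,Q)>0$. The $L^4$ and $L^2$ norms are equivalent on the second chaos, so $\Lambda_N(g^1,Q)$ is bounded in $L^2$. It therefore does not tend to zero in probability.

Thus $\Lambda_N\to0$ in probability under the law of $(g^1,g^2)$, but not under the law of $(g^1,g^2+Q)$. The former law is equivalent to $\mu_B\otimes\mu_B$ by \eqref{Kak}.
\end{proof}

\paragraph{Remark 3.1.} For systems, the symmetry used in \eqref{cancel} corresponds to the trilinear condition for coupled KPZ equations \cite{FH}. A formal computation suggests that an analogue of Theorem \ref{T1} holds when $(\sigma\sigma^*)^{-1}$ is the Hessian of a function. We do not prove this. We also leave open the scalar case with merely Lipschitz $\sigma$.

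\appendix
\section{Appendix}

Under (A2), equation \eqref{E0} has a unique mild solution for each initial value in $H$, and it is a Markov process; see \cite{DZ,PZ}. Part (2) below is a form of the log-Harnack inequality of \cite{WZ}. We include a short proof, using a nonlinear version of the controlled equation in \cite[Theorem 1.2]{BWY}; see also \cite{W11}.

\begin{thm}\label{TA}
Assume {\rm (A2)}, and let $u$ solve \eqref{E0} with $u(0)=\varphi\in H$.
\begin{enumerate}
\item[$(1)$] For $\beta\in(0,\frac12)$, $p\ge1$ and $t>0$, $\ \sup_{\varphi}\sup_{s\le t}\E[u(s)-S_s\varphi]_\beta^p<\infty$.
\item[$(2)$] For $t\in(0,1]$ and $\varphi,\varphi'\in H$, the relative entropy of $P_t(\varphi,\cdot)$ with respect to $P_t(\varphi',\cdot)$ is at most $C\|\varphi-\varphi'\|^2/t$. Consequently, for such $t$ and measurable $|f|\le1$,
\begin{equation}\label{grad}
|P_tf(\varphi)-P_tf(\varphi')|\le Ct^{-1/2}\|\varphi-\varphi'\|.
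\end{equation}
Moreover, all the measures $P_t(\varphi,\cdot)$, $t>0$, $\varphi\in H$, are equivalent.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Since $\sigma$ is bounded and $\int_0^t\|p_s(x-\cdot)-p_s(y-\cdot)\|^2\d s\lesssim|x-y|$, this follows from Burkholder's inequality and Kolmogorov's criterion.

(2) Let $\varrho(s)=1-s/t$. On $[0,t)$ solve
$$\d Z=\tfrac12\Delta Z\,\d s+\varrho^{-1}\{\sigma(u+\varrho Z)-\sigma(u)\}\d W,\qquad Z(0)=\varphi'-\varphi .$$
The noise coefficient vanishes at $Z=0$ and is Lipschitz in $Z$, uniformly in $s$. Hence $\sup_{s<t}\E\|Z(s)\|^2\le C\|\varphi-\varphi'\|^2$. The process $Y=u+\varrho Z$ satisfies $Y(0)=\varphi'$, $Y(t)=u(t)$ and
$$\d Y=\big\{\tfrac12\Delta Y-Z/t\big\}\d s+\sigma(Y)\d W.$$
Switch off the drift $-Z/t$ when $\int_0^s\|Z\|^2$ reaches $n$, apply Girsanov's theorem, and let $n\to\infty$. By lower semicontinuity, the entropy of the law of $Y(t)$ with respect to $P_t(\varphi',\cdot)$ is at most
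$$\frac1{2t^2}\,\E\int_0^t\|Z/\sigma(Y)\|^2\d s\le\frac Ct\|\varphi-\varphi'\|^2.$$
Pinsker's inequality gives \eqref{grad}. Finite entropy gives equivalence for each fixed $t\le1$, and the Chapman--Kolmogorov equation extends it to arbitrary pairs of times.
\end{proof}

\end{document}
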